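\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Search}{\mathrm{Search}}

\begin{document}
\title{Near-Optimal Approximation of Nonnegative Tensor Norms via NEST}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The largest singular value of a nonnegative tensor governs rank-one approximation of multiway data and the maximization of polynomials with nonnegative coefficients over the sphere. For order $k\ge3$ and dimension $n$, the best known polynomial-time approximation ratio has been of order $n^{k/4-1/2}$. We introduce a deterministic procedure, nested entropy search with transplantation (NEST), which attains ratio $n^{\varepsilon}$ in polynomial time for every fixed $k$ and $\varepsilon>0$. It allows an arbitrary $\ell_p$ constraint on each mode, and so also covers all hypercontractive norms of nonnegative matrices. We further prove that, under the gap exponential time hypothesis, no polynomial-time algorithm attains ratio $n^{o(1)}$ in the Euclidean case for any $k\ge3$. Under that hypothesis, the two results settle the polynomial-time approximability of the Euclidean problem.
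\end{abstract}

\textit{Running title}: NEST

\textit{Key words}: Nonnegative tensor; Rank-one approximation; Polynomial optimization; Hypercontractive norm; Entropy; Hardness of approximation

\section{Introduction}

Extracting the dominant rank-one component of a multiway array is a basic task in statistics and optimization, and the array is often nonnegative. In network analysis, for instance, it counts interactions among several types of entities, and its leading singular vectors point to groups that interact unusually often. In quantum information, the largest singular value of a state with nonnegative amplitudes determines its geometric entanglement. For a matrix under Euclidean constraints, one eigenvalue computation solves the problem. From order three onward it is NP-hard, even with nonnegative entries \citep{nesterov,hillar}, so one asks how well it can be approximated.

One line of work rests on nonlinear Perron--Frobenius theory. Suppose that the $r$th vector is constrained in the $\ell_{p_r}$ norm. If $\sum_r1/p_r\le1$, the problem has a hidden convexity, and power iterations find the global optimum under irreducibility conditions \citep{boyd,friedland,gautier}. In particular, \citet{bv} computed the $p\to q$ norm of a nonnegative matrix in polynomial time for $p\ge q$. This range excludes Euclidean constraints for every order $k\ge3$, and it excludes the hypercontractive matrix norms with $p<q$.

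A second line gives approximation guarantees outside that range. For arbitrary tensors of order $k$ and dimension $n$, \citet{he} obtained the Euclidean ratio $n^{k/2-1}$. For polynomials with nonnegative coefficients, \citet{bks} gave a quasi-polynomial algorithm with additive error. The error is measured against the spectral norm of a matrix representing the polynomial, which can exceed the optimum by a power of $n$. \citet{bgglt} obtained the multiplicative ratio $O_k((n/t)^{k/4-1/2})$ in time $n^{O(t)}$ for nonnegative coefficients. To our knowledge, this is the best previous guarantee. For hypercontractive norms of general matrices, see \citet{ht}, whose ratio for the $2\to4$ norm is the eighth root of the dimension.

In polynomial time, all these multiplicative ratios are fixed powers of the dimension. \citet{bgglt} also exhibited a polynomial integrality gap for the basic relaxation of nonnegative quartics. It has remained open whether some fixed power of $n$ must be lost.

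We show that it need not be. Our procedure, nested entropy search with transplantation (NEST), works with probability distributions on the nonzero entries of the tensor. It repeatedly replaces one marginal of the current distribution by a marginal found in a recursive search. It uses no convex relaxation.

The paper makes three contributions. First, NEST attains ratio $n^\varepsilon$ in polynomial time for every fixed order and every $\varepsilon>0$, and a polylogarithmic ratio in subexponential time. Second, these guarantees hold for all exponents $p_1,\dots,p_k\in[1,\infty]$, which yields results for polynomials, matrix norms and hypergraph densities. Third, under the gap exponential time hypothesis (Gap-ETH), the exponent $\varepsilon$ cannot be replaced by any function tending to zero, already for Euclidean constraints and zero-one tensors of order three.

Section~\ref{sec:method} presents NEST and Section~\ref{sec:imp} its implementation. Section~\ref{sec:theory} states the upper and lower bounds, Section~\ref{sec:app} gives applications, and Section~\ref{sec:dis} lists remaining questions. The proofs are in the Appendix.

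\section{Nested entropy search with transplantation (NEST)}\label{sec:method}

\subsection{Tensor model and problem formulation}

Let $T=(T_i)$ be a nonnegative tensor indexed by $i=(i_1,\dots,i_k)\in[n]^k$, where $k\ge2$. Modes of unequal dimension can be padded with zeros. Write $\Omega=\{i:T_i>0\}$ and $m=|\Omega|\le n^k$. We assume $m\ge2$, the other cases being trivial. For $\bp=(p_1,\dots,p_k)\in[1,\infty]^k$, put $a_r=1/p_r$ and define
\[
T(\bx_1,\dots,\bx_k)=\sum_{i\in\Omega}T_i\prod_{r=1}^k\bx_r(i_r),
\qquad
\|T\|_{\bp}=\max_{\|\bx_r\|_{p_r}\le1}T(\bx_1,\dots,\bx_k).
\]
The maximum is attained at nonnegative vectors. When all $p_r=2$, we write $\|T\|$; this is the largest singular value, also called the spectral or injective norm. An algorithm has ratio $\rho$ if it returns a value between $\|T\|_{\bp}/\rho$ and $\|T\|_{\bp}$. NEST also returns feasible vectors attaining its value.

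For a distribution $\nu$ on $\Omega$, let $\nu_r$ be the marginal of the $r$th coordinate. The entrywise powers $\nu_1^{a_1},\dots,\nu_k^{a_k}$, with $0^0=1$, are feasible. Their value is
\[
Z(\nu)=\sum_{i\in\Omega}T_i\prod_{r=1}^k\nu_r(i_r)^{a_r}.
\]
Our aim is to find $\nu$ with $Z(\nu)$ large. Logarithms are natural, $H$ denotes Shannon entropy, and $I$ denotes mutual information.

\subsection{Description of NEST}

We start from a known variational formula. It is the finite form of the duality between Brascamp--Lieb and entropy inequalities \citep{carlen}.

\begin{proposition}\label{prop:var}
We have $\log\|T\|_{\bp}=\max_\mu F(\mu)$, where $\mu$ ranges over distributions on $\Omega$ and
\[
F(\mu)=\sum_{i\in\Omega}\mu(i)\log T_i+H(\mu)-\sum_{r=1}^ka_rH(\mu_r).
\]
\end{proposition}

When $\sum_ra_r>1$, the function $F$ need not be concave. NEST explores its domain with two operations. For a distribution $\nu$ that is positive on $\Omega$ and any distribution $\nu'$ on $\Omega$, let
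\[
(R\nu)(i)=\frac{T_i\prod_r\nu_r(i_r)^{a_r}}{Z(\nu)},
\qquad
G_r(\nu,\nu')(i)=\nu'_r(i_r)\,\frac{\nu(i)}{\nu_r(i_r)}.
\]
The \emph{refresh} $R$ is a form of power iteration. The \emph{transplant} $G_r$ takes the $r$th marginal from $\nu'$ and the conditional law of the other coordinates from $\nu$. It is one step of iterative proportional fitting \citep{deming}.

Fix a depth $J\ge1$ and set
\[
M=2(k+1)J^2,\qquad \eta=\frac{2\log m}{M}.
\]
Let $\mathcal D$ be the set of the $m$ point masses on $\Omega$. Let $\langle\nu\rangle$ denote a positive rational distribution on $\Omega$ with
\begin{equation}\label{eq:round}
\langle\nu\rangle(i)\ge e^{-\eta/2}\nu(i)\qquad(i\in\Omega),
\end{equation}
computed by the deterministic rule of Section~\ref{sec:imp}.

\medskip
\noindent\textbf{Algorithm 1 (NEST).} Call $\Search(1,\nu)$ with $\nu$ uniform on $\Omega$. Among the distributions generated in this call and all its subcalls, select one with the largest value of $Z$. The routine $\Search(j,\nu)$ is as follows.
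\begin{enumerate}
\item If $j=J$, return $\mathcal D$.
\item Set $\mathcal L_0=\{\nu\}$. For $t=0,\dots,M-1$, form $\mathcal L_{t+1}$ by doing the following for each $\pi\in\mathcal L_t$:
\begin{enumerate}
\item add $\langle R\pi\rangle$;
\item call $\Search(j+1,\pi)$, and add $\langle G_r(\pi,\pi')\rangle$ for every returned $\pi'$ and every $r\in[k]$.
\end{enumerate}
\item Return $\mathcal D\cup\mathcal L_0\cup\dots\cup\mathcal L_M$.
\end{enumerate}

\begin{proposition}\label{prop:size}
NEST generates at most $(4km)^{(M+2)^{J-1}}$ distributions, counted with repetition.
\end{proposition}

Each candidate thus comes from boundedly many guessed entries, whose information is propagated through the tensor. Guessing and propagation also underlie the densest subgraph algorithms of \citet{fs} and \citet{bccfv}.

\section{Implementation of NEST}\label{sec:imp}

\paragraph{Precision.}
Put $Q=3mM$. Given $\nu$, compute a number $y_i$ within $1/2$ of $Q\nu(i)$ and let $b_i=\max\{1,\lceil y_i+1/2\rceil\}$. Then $Q\nu(i)\le b_i\le Q\nu(i)+2$. Define $\langle\nu\rangle(i)=b_i/\sum_{i'}b_{i'}$. Inequality \eqref{eq:round} holds because
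\[
\log(1+2m/Q)\le\frac2{3M}\le\frac{\log m}M.
\]
Every stored distribution is described by $m$ integers of $O(\log(mM))$ bits. For rational $T_i$ and $a_r$, each operation therefore takes time polynomial in $M$ and the input length.

\paragraph{Output.}
Write $Z^*$ for the largest value of $Z$ over the generated distributions. To avoid comparing irrational numbers, round each entry of each vector $\nu_r^{a_r}$ down to a rational, losing a factor of at most $2^{1/(kJ^2)}$. Evaluate $T$ exactly at these vectors and return the best tuple $(\widehat\bx_1,\dots,\widehat\bx_k)$. It is feasible and satisfies
\begin{equation}\label{eq:out}
T(\widehat\bx_1,\dots,\widehat\bx_k)\ge 2^{-1/J^2}Z^*\ge m^{-1/J^2}Z^*.
\end{equation}

\section{Approximation properties of NEST}\label{sec:theory}

\subsection{Technical conditions}

\begin{condition}[Nonnegativity]\label{con:pos}
The entries of $T$ are nonnegative. In statements about running time, the entries and the numbers $a_r$ are rational, and factors polynomial in the input length are omitted.
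\end{condition}

\begin{condition}[Gap-ETH]\label{con:eth}
There are constants $c>0$ and $\delta\in(0,1/2]$ with the following property. No deterministic algorithm running in time $O(e^{cv})$ distinguishes satisfiable 3-CNF formulas with $v$ clauses from those in which every assignment satisfies at most $(1-\delta)v$ clauses.
\end{condition}

Condition~\ref{con:pos} is the only assumption behind the algorithmic results. We need no irreducibility, spectral gap or bound on the ratios of entries. Condition~\ref{con:eth} is an unproved but widely used complexity hypothesis of \citet{dinur} and \citet{mr}. It enters only Theorem~\ref{th:hard}.

\subsection{Main results}

\begin{theorem}[Approximation guarantee]\label{th:main}
Under Condition~\ref{con:pos}, for every $k\ge2$, $\bp\in[1,\infty]^k$ and $J\ge1$, NEST returns nonnegative feasible vectors with
\[
T(\widehat\bx_1,\dots,\widehat\bx_k)\ge m^{-2/J}\,\|T\|_{\bp}.
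\]
\end{theorem}

The proof draws an entry $X$ from an optimizer of $F$ and gradually reveals side information $W$ about it. Let $h$ be the entropy of $X$ given $W$. Let $c$ be the expected code length of $X$ under a generated distribution chosen according to $W$. At level $j$, we take steps that increase $h-(j/J)c$. If the next level improves the analogous quantity for one coordinate, a transplant transfers that entire improvement to the current level. When no transplant helps, the marginal entropies, which cause the nonconcavity, are under control. When no refresh helps, the code lengths are controlled by $Z^*$. These comparisons telescope from level $0$, where we see the optimum, to level $J$, where $X$ is fully revealed.

Conditioning with an entropy potential is familiar from correlation rounding \citep{brs,bks}. The conditionally independent resampling that we use to analyze a transplant is the copy construction of \citet{zy}. Testing an extremal entropy functional against such constructions is also central to \citet{ggmt}. The new element is the nested family of potentials $h-(j/J)c$ and the transfer between consecutive levels.

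\begin{corollary}[Polynomial and subexponential time]\label{cor:time}
Fix $k\ge2$ and assume Condition~\ref{con:pos}.
\begin{enumerate}
\item[(a)] For every $\varepsilon\in(0,1/2]$, NEST attains ratio $n^\varepsilon$ in time $n^{\exp\{O_k(\varepsilon^{-1}\log(1/\varepsilon))\}}$.
\item[(b)] For every fixed $\gamma\in(0,1)$ and all large $n$, it attains ratio $(\log n)^{7k/\gamma}$ in time $\exp(n^\gamma)$.
\end{enumerate}
\end{corollary}

The degree of the polynomial in part (a) grows as $\varepsilon$ decreases. The next theorem shows that some growth is unavoidable.

\begin{theorem}[Optimality]\label{th:hard}
Assume Condition~\ref{con:eth} and fix $k\ge3$. There are $c_1,\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, no deterministic algorithm running in time
\[
O\bigl(n^{c_1/(\varepsilon\log^2(1/\varepsilon))}\bigr)
\]
approximates $\|T\|$ within $n^\varepsilon$ for all zero-one tensors of order $k$ and all large $n$. In particular, no polynomial-time algorithm has ratio $n^{o(1)}$. The same holds for maximizing a homogeneous polynomial of degree $k$ with zero-one coefficients over the Euclidean unit sphere.
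\end{theorem}

The reduction is a birthday repetition in the sense of \citet{aim}. Its parameters follow \citet{manurangsi}, and information-theoretic analysis of such reductions goes back to \citet{bkrw}; both papers concern dense subgraphs. Related lower bounds from unentangled quantum proofs appear in \citet{hm} and, for nonnegative amplitudes, in \citet{lw}.

\section{Applications}\label{sec:app}

The guarantee transfers to three familiar problems.

\begin{corollary}\label{cor:app}
Fix $k\ge2$ and $\varepsilon>0$. Each of the following can be done in deterministic polynomial time for rational data.
\begin{enumerate}
\item[(a)] \emph{Polynomials.} Given $p\in[1,\infty]$ and a homogeneous polynomial $f$ of degree $k$ in $n$ variables with nonnegative coefficients, maximize $f$ over the unit $\ell_p$ ball within ratio $k^kn^\varepsilon$.
\item[(b)] \emph{Matrix norms.} Given $p,q\in[1,\infty]$ and a nonnegative matrix $B$ with at most $n$ rows and $n$ columns, approximate $\|B\|_{p\to q}=\max_{\|\bx\|_p\le1}\|B\bx\|_q$ within ratio $n^\varepsilon$.
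\item[(c)] \emph{Hypergraph densities.} Given nonnegative weights $T_i$ and exponents $a_r\in[0,1]$, maximize
\[
\frac{\sum_{i\in S_1\times\dots\times S_k}T_i}{|S_1|^{a_1}\cdots|S_k|^{a_k}}
\]
over nonempty $S_1,\dots,S_k\subseteq[n]$ within ratio $n^\varepsilon(1+\log n)^k$.
\end{enumerate}
\end{corollary}

For $p=2$, part (a) replaces the exponent $k/4-1/2$ of \citet{bgglt} by an arbitrarily small one. Part (b) includes the whole range $p<q$.

\section{Discussion}\label{sec:dis}

For nonnegative tensors of any fixed order, every positive approximation exponent is achievable in polynomial time. Under Gap-ETH, this is the limit for the Euclidean norm from order three onward. NEST enumerates very many candidates, so the result is one about complexity, and we make no claim of practical speed.

Three questions remain. The degree of the running time is exponential in $\varepsilon^{-1}\log(1/\varepsilon)$, while our lower bound on it is nearly linear in $1/\varepsilon$; in particular, we do not know whether a quasi-polynomial approximation scheme exists. Theorem~\ref{th:hard} does not address hypercontractive matrix norms. Finally, the proof treats entries as probability weights and gives no guarantee for tensors with mixed signs.

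\appendix
\section{Proofs of the algorithmic results}

\subsection{Proof of Proposition~\ref{prop:var}}

For $X\sim\mu$, Jensen's inequality gives
\[
F(\mu)=\E\log\frac{T_X\prod_r\mu_r(X_r)^{a_r}}{\mu(X)}\le\log Z(\mu)\le\log\|T\|_{\bp}.
\]
Conversely, take nonnegative maximizers $\bx_r$ and put $\mu(i)=T_i\prod_r\bx_r(i_r)/\|T\|_{\bp}$. Then
\[
\E\log T_X+H(\mu)=\log\|T\|_{\bp}-\sum_r\E\log\bx_r(X_r).
\]
Moreover, $-\E\log\bx_r(X_r)\ge a_rH(\mu_r)$. For finite $p_r$, this is Gibbs' inequality for the subprobability vector $\bx_r^{p_r}$. For $p_r=\infty$, it follows from $\bx_r\le1$. Hence $F(\mu)\ge\log\|T\|_{\bp}$. \qed

\subsection{Proof of Proposition~\ref{prop:size}}

Set $N_J=m$ and $N_j=(4kN_{j+1})^{M+1}$. We claim that a call at level $j$, including its subcalls, generates at most $N_j$ distributions. This is clear for $j=J$. For $j<J$, write $N=N_{j+1}\ge m$. The layers have at most $\sum_{t=0}^M(kN+1)^t\le(kN+2)^M$ members, and each member starts at most one subcall. The total is at most
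\[
m+(N+1)(kN+2)^M\le(4kN)^{M+1}.
\]
The proposition follows from $4kN_j\le(4kN_{j+1})^{M+2}$. \qed

\subsection{Proof of Theorem~\ref{th:main}}

Fix a maximizer $\mu$ of $F$, and put
\[
\tau=\sum_i\mu(i)\log(T_i/Z^*).
\]
The point mass at $i$ is generated and has value $T_i$. Thus $Z^*\ge\max_iT_i$ and $\tau\le0$.

A \emph{state} $\sigma$ consists of the joint law of a pair $(W,X)$ and a distribution $\nu^w$ on $\Omega$ for each value $w$ of $W$. We require that $X\sim\mu$, that $W$ take finitely many values, each with positive probability, and that $\nu^W(X)>0$ almost surely. States occur only in the analysis. Define
\begin{align*}
h_0&=H(X\mid W),& c_0&=-\E\log\nu^W(X),\\
h_r&=H(X_r\mid W),& c_r&=-\E\log\nu_r^W(X_r)\qquad(1\le r\le k).
\end{align*}
These numbers are finite and nonnegative, and $h_0\le\min\{c_0,\log m\}$. Further define
\begin{align*}
g_{j,r}&=h_r-\frac jJ\,c_r&&(0\le j\le J,\ 0\le r\le k),\\
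U_j&=\Bigl(1-\frac jJ\Bigr)\tau+g_{j+1,0}-\sum_{r=1}^ka_rg_{j,r}&&(0\le j<J),\\
C&=\tau+c_0-\sum_{r=1}^ka_rc_r.
\end{align*}
Directly from the definitions,
\begin{equation}\label{eq:shift}
U_{j-1}=U_j+C/J\qquad(1\le j<J).
\end{equation}

A state $\sigma'$, with pair $(W',X')$, \emph{refines} $\sigma$ through a map $\varphi$ if $(\varphi(W'),X')$ has the law of $(W,X)$. Refinement is transitive. It places no restriction on the attached distributions, which we write as $\nu^w$ for $\sigma$ and $\pi^{w'}$ for $\sigma'$.

\begin{lemma}\label{lem:moves}
Let $1\le j\le J$. Let $\sigma$ be a state whose distributions are positive on $\Omega$ and are generated by NEST.
\begin{enumerate}
\item[(a)] Replacing every $\nu^w$ by $R\nu^w$ changes $g_{j,0}$ by at least $(j/J)C(\sigma)$.
\item[(b)] Let $\sigma'$ refine $\sigma$ through $\varphi$, and let $r\in[k]$. There is a state $\sigma^*$, also refining $\sigma$ through $\varphi$, whose distributions are $G_r(\nu^{\varphi(w')},\pi^{w'})$ and which satisfies
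\[
g_{j,0}(\sigma^*)-g_{j,0}(\sigma)=g_{j,r}(\sigma')-g_{j,r}(\sigma).
\]
\item[(c)] In any state, rounding all distributions as in \eqref{eq:round} lowers $g_{j,0}$ by at most $\eta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the entropy $h_0$ is unchanged. Since $Z(\nu^w)\le Z^*$, the new value of $c_0$ is
\[
\E\log Z(\nu^W)-\E\log T_X+\sum_ra_rc_r\le-\tau+\sum_ra_rc_r=c_0(\sigma)-C(\sigma).
\]

For (b), define the law of $(W^*,X^*)$ by
\[
\PP(W^*=w',X^*=i)=\PP(W'=w',X'_r=i_r)\;\PP\bigl(X=i\mid W=\varphi(w'),X_r=i_r\bigr).
\]
Whenever the first factor is positive, so is the probability of the conditioning event. Summing over $w'\in\varphi^{-1}(w)$ shows that $(\varphi(W^*),X^*)$ has the law of $(W,X)$. In particular, $X^*\sim\mu$. Also, $(W^*,X_r^*)$ has the law of $(W',X_r')$. The chain rule gives
\[
h_0(\sigma^*)=H(X'_r\mid W')+H(X\mid W,X_r)=h_r(\sigma')+h_0(\sigma)-h_r(\sigma).
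\]
The same two identities in law give
\begin{align*}
c_0(\sigma^*)&=-\E\log\pi_r^{W^*}(X_r^*)-\E\log\frac{\nu^{\varphi(W^*)}(X^*)}{\nu_r^{\varphi(W^*)}(X_r^*)}\\
&=c_r(\sigma')+c_0(\sigma)-c_r(\sigma).
\end{align*}
This is finite, so $\sigma^*$ is a state. Subtracting $j/J$ times the second identity from the first proves (b).

In (c), $h_0$ is unchanged and $c_0$ increases by at most $\eta/2$.
\end{proof}

\begin{lemma}\label{lem:level}
Let $1\le j\le J$, and let $\sigma$ be a state such that NEST calls $\Search(j,\nu^w)$ for every $w$. Then some state $\sigma'$ refines $\sigma$ through a map $\varphi$, has $\pi^{w'}\in\Search(j,\nu^{\varphi(w')})$ for every $w'$, and satisfies
\begin{equation}\label{eq:level}
g_{j,0}(\sigma')\ge g_{j,0}(\sigma),\qquad U_{j-1}(\sigma')\le(J-j)(k+1)\eta.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $g_{j,0}(\sigma)\le0$. Take $W'=(W,X)$ and $X'=X$, and attach to $W'$ the point mass at $X$, which belongs to $\mathcal D$. All $h_r$ and $c_r$ vanish. Thus $g_{j,0}(\sigma')=0$ and $U_{j-1}(\sigma')=\{1-(j-1)/J\}\tau\le0$, which proves \eqref{eq:level}. This case always applies when $j=J$, because $h_0\le c_0$.

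We continue by downward induction on $j$. Let $j<J$ and $g_{j,0}(\sigma)>0$. We construct successive refinements $\sigma_0=\sigma,\sigma_1,\dots$ with two properties:
\begin{enumerate}
\item[(i)] a label of $\sigma_t$ that maps to $w$ carries a distribution in layer $\mathcal L_t$ of $\Search(j,\nu^w)$;
\item[(ii)] $g_{j,0}(\sigma_t)>t\eta/2$.
\end{enumerate}
Since $g_{j,0}\le\log m=M\eta/2$, property (ii) forces $t<M$. NEST therefore makes a call at level $j+1$ on each distribution of $\sigma_t$. The induction hypothesis provides a refinement $\widetilde\sigma_t$ of $\sigma_t$, with distributions returned by these calls, such that
\begin{equation}\label{eq:ind}
g_{j+1,0}(\widetilde\sigma_t)\ge g_{j+1,0}(\sigma_t),\qquad
U_j(\widetilde\sigma_t)\le(J-j-1)(k+1)\eta.
\end{equation}

If $(j/J)C(\sigma_t)>\eta$, obtain $\sigma_{t+1}$ by applying Lemma~\ref{lem:moves}(a) and rounding. Otherwise, if $g_{j,r}(\widetilde\sigma_t)-g_{j,r}(\sigma_t)>\eta$ for some $r\in[k]$, obtain $\sigma_{t+1}$ by applying Lemma~\ref{lem:moves}(b) and rounding. These are steps 2(a) and 2(b) of Algorithm~1, so (i) is preserved. By Lemma~\ref{lem:moves}(c), the quantity $g_{j,0}$ increases by more than $\eta/2$, so (ii) is preserved.

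As $t<M$ throughout, we reach an index $t$ at which neither case applies. Since $j\ge1$, we then have
\begin{equation}\label{eq:stop}
C(\sigma_t)/J\le\eta,\qquad g_{j,r}(\sigma_t)\ge g_{j,r}(\widetilde\sigma_t)-\eta\quad(r\in[k]).
\end{equation}
The first inequality of \eqref{eq:ind}, the second of \eqref{eq:stop}, and $0\le a_r\le1$ give $U_j(\sigma_t)\le U_j(\widetilde\sigma_t)+k\eta$. By \eqref{eq:shift},
\[
U_{j-1}(\sigma_t)\le U_j(\widetilde\sigma_t)+(k+1)\eta\le(J-j)(k+1)\eta.
\]
Every step increased $g_{j,0}$, so $\sigma'=\sigma_t$ satisfies \eqref{eq:level}.
\end{proof}

To finish, let $\sigma$ be the state with constant $W$ and the uniform distribution on $\Omega$. It has $c_0=\log m$, so Proposition~\ref{prop:var} yields
\[
U_0(\sigma)=\tau+H(\mu)-\frac{\log m}J-\sum_ra_rH(\mu_r)=\log\frac{\|T\|_{\bp}}{Z^*}-\frac{\log m}J.
\]
Let $\sigma'$ be given by Lemma~\ref{lem:level} with $j=1$. We have $g_{1,0}(\sigma')\ge g_{1,0}(\sigma)$. We also have $g_{0,r}(\sigma')=h_r(\sigma')\le H(\mu_r)=g_{0,r}(\sigma)$ for $r\in[k]$. Hence
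\[
U_0(\sigma)\le U_0(\sigma')\le(J-1)(k+1)\eta=\frac{J-1}{J^2}\log m.
\]
It follows that $\|T\|_{\bp}\le m^{2/J-1/J^2}Z^*$. Together with \eqref{eq:out}, this proves the theorem. \qed

\subsection{Proof of Corollary~\ref{cor:time}}

For (a), take $J=\lceil2k/\varepsilon\rceil$ in Theorem~\ref{th:main} and Proposition~\ref{prop:size}, and use $m\le n^k$. For (b), take $J=\lfloor\gamma\log n/(3\log\log n)\rfloor$. For large $n$, we have $M+2\le(\log n)^2$ and hence $(M+2)^J\le n^{2\gamma/3}$, which gives the time bound. The ratio is at most $n^{2k/J}\le(\log n)^{7k/\gamma}$. \qed

\subsection{Proof of Corollary~\ref{cor:app}}

(a) Write $f(\bx)=T(\bx,\dots,\bx)$ with $T$ nonnegative, and take all $p_r=p$. The maximum of $f$ is at most $\|T\|_{\bp}$. The vector $\bx=k^{-1}\sum_r\widehat\bx_r$ is feasible, and nonnegativity gives $f(\bx)\ge k^{-k}T(\widehat\bx_1,\dots,\widehat\bx_k)$.

(b) By duality, this is the case $k=2$, $a_1=1-1/q$ and $a_2=1/p$.

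(c) Normalized indicator vectors are feasible, so the optimal density is at most $\|T\|_{\bp}$. Let $S_r(t)=\{u:\widehat\bx_r(u)>t\}$, so that $\widehat\bx_r=\int_0^1\mathbf 1_{S_r(t)}\,dt$. A nonempty level set satisfies $|S_r(t)|^{a_r}\le\min\{n,1/t\}$, and this bound integrates to $1+\log n$ over $(0,1)$. By multilinearity, one of the at most $n^k$ tuples of nonempty level sets has density at least $T(\widehat\bx_1,\dots,\widehat\bx_k)/(1+\log n)^k$. \qed

\section{Proof of Theorem~\ref{th:hard}}

Given a graph and an integer $D\ge1$, define a zero-one tensor $T$ of order three. Its first two indices are vertex sets $A,B$ of size $D$, and its third is a vertex set $S$ of size $2D$. Set $T_{A,B,S}=1$ exactly when $S=A\cup B$ and $S$ is a clique.

We use the theorem of \citet{ms} in the following form. If every clique has at most $\omega$ vertices and $z$ is a nonnegative vector, then
\begin{equation}\label{eq:ms}
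\sum_{(u,u')\ \mathrm{nonadjacent}}z_uz_{u'}\ge\frac1\omega\Bigl(\sum_uz_u\Bigr)^2,
\end{equation}
where the sum is over ordered pairs and includes $u=u'$.

\begin{lemma}\label{lem:clique}
Put $L=\log\binom{2D}D-2\log\|T\|$, with $L=\infty$ if $T=0$.
\begin{enumerate}
\item[(a)] If there is a clique of size $v>2D$, then $L\le D^2/(v-2D)$.
\item[(b)] If every clique has at most $\omega$ vertices, then $L\ge D^2/\omega-8D^3/\omega^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use unit vectors that are constant on the subsets of the clique and zero elsewhere. They give
\[
\|T\|^2\ge\binom v{2D}\binom{2D}D^2\Big/\binom vD^2=\binom{2D}D\prod_{l=0}^{D-1}\frac{v-D-l}{v-l}.
\]
Each factor of the product is at least $\exp\{-D/(v-2D)\}$.

For (b), assume $T\ne0$ and draw $(A,B,S)$ from a maximizer in Proposition~\ref{prop:var}. Then
\[
2\log\|T\|=2H(A,B)-H(A)-H(B)-H(S)=H(A\mid S)-I(A;B).
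\]
Thus $L=I(A;B)+\Delta$, where $\Delta=\log\binom{2D}D-H(A\mid S)\ge0$.

Order $A$ and $B$ independently and uniformly at random, obtaining sequences $\alpha$ and $\beta$. Let $E_l=\{\alpha_l,\beta_l\}$ and $E=(E_1,\dots,E_D)$. Let the bit $\xi_l$ indicate whether $\alpha_l$ precedes $\beta_l$ in a fixed order of the vertices. We have
\[
\log(2D)!-\Delta=H(\alpha,\beta\mid S)=H(E\mid S)+H(\xi\mid E)
\]
and $H(E\mid S)\le\log\{(2D)!/2^D\}$. The nonnegative numbers $\Delta_l=\log2-H(\xi_l\mid E,\xi_{<l})$ therefore sum to at most $\Delta$.

Given $(E,\xi_{<l})$, the laws of $\alpha_l$ and $\beta_l$ on $E_l$ are $(\theta,1-\theta)$ and $(1-\theta,\theta)$ for some random $\theta$. Their total variation distance is $|2\theta-1|$. The inequalities of Pinsker and Jensen give
\begin{equation}\label{eq:pinsker}
\E|2\theta-1|\le\sqrt{2\Delta_l}.
\end{equation}

Fix $i,j\in[D]$, and put $Y=(\alpha_{<i},\beta_{<j})$ and $l=\max\{i,j\}$. Let $P$ and $P'$ be the conditional laws of $\alpha_i$ and $\beta_j$ given $Y$, and let $t(Y)$ be their total variation distance. Because the orderings are random, $P$ and $P'$ are also the conditional laws of $\alpha_l$ and $\beta_l$ given $Y$. Since $Y$ is a function of $(E,\xi_{<l})$, convexity of total variation and \eqref{eq:pinsker} imply $\E\,t(Y)\le\sqrt{2\Delta_l}$.

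The vertices $\alpha_i$ and $\beta_j$ are always adjacent. Under $P\otimes P'$, however, a pair is nonadjacent with probability at least $\{1-t(Y)\}^2/\omega$, by \eqref{eq:ms} with $z=\min\{P,P'\}$. Data processing for relative entropy gives
\[
I(\alpha_i;\beta_j\mid Y)\ge-\E\log\Bigl(1-\frac{\{1-t(Y)\}^2}\omega\Bigr)\ge\frac{1-2\sqrt{2\Delta_l}}\omega.
\]
By the chain rule, the left sides sum over $(i,j)$ to $I(\alpha;\beta)=I(A;B)$. Each $l$ occurs at most $2D$ times, and $\sum_l\sqrt{\Delta_l}\le\sqrt{D\Delta}$. Consequently,
\[
L\ge\frac{D^2}\omega-\frac{4\sqrt2\,D^{3/2}}\omega\sqrt\Delta+\Delta\ge\frac{D^2}\omega-\frac{8D^3}{\omega^2}.\qedhere
\]
\end{proof}

Take a 3-CNF formula with $v$ clauses. Form the standard graph whose $3v$ vertices are its literal occurrences, joining two occurrences if they lie in different clauses and are not contradictory. Its clique number equals the largest number of simultaneously satisfiable clauses. Set
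\[
\ell=\log(1/\varepsilon),\qquad\kappa=20\varepsilon\ell/\delta,\qquad D=\lceil\kappa v\rceil,\qquad\rho=D/v.
\]
For small $\varepsilon$ and large $v$, we have $\rho\le2\kappa\le\delta/100$ and $3e/(2\kappa)\le1/\varepsilon$. After padding, the tensor has dimension $n=\binom{3v}{2D}$, and
\begin{equation}\label{eq:dim}
\log n\le2D\log\frac{3ev}{2D}\le2D\ell\le\frac{80\varepsilon\ell^2}\delta\,v.
\end{equation}

If the formula is satisfiable, Lemma~\ref{lem:clique}(a) gives $L\le(1+3\rho)D^2/v$. If at most $(1-\delta)v$ clauses can be satisfied, Lemma~\ref{lem:clique}(b) with $\omega=(1-\delta)v$ gives
\[
L\ge(1+\delta)(1-16\rho)D^2/v\ge(1+\delta-24\rho)D^2/v.
\]
The resulting thresholds for $\log\|T\|$ differ by at least
\[
\frac{(\delta-27\rho)D^2}{2v}\ge\frac{\delta\kappa D}4=5\varepsilon\ell D\ge\frac52\,\varepsilon\log n.
\]
An approximation with ratio $n^\varepsilon$ therefore distinguishes the two cases.

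Put $c_1=c\delta/80$ and $b=c_1/(\varepsilon\ell^2)$, and take $\varepsilon_0$ small enough that $b\ge4$. The tensor can be written down in time $O(n^4)$. An approximation algorithm running in time $O(n^b)$ would thus decide the gap problem in time $O(e^{cv})$, by \eqref{eq:dim}. This contradicts Condition~\ref{con:eth}. Since $b\to\infty$ as $\varepsilon\to0$, ratio $n^{o(1)}$ in polynomial time is excluded as well.

For $k>3$, append modes supported on a single coordinate, which leaves the norm unchanged. Finally, regard $T(\bx_1,\dots,\bx_k)$ as a polynomial in $kn$ variables. Its maximum over the unit sphere is $k^{-k/2}\|T\|$, and $(kn)^\varepsilon\le n^{2\varepsilon}$ for large $n$. The same reduction therefore applies to polynomials. \qed

\end{document}
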